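\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{propalph}{Proposition}
\renewcommand{\thepropalph}{\Alph{propalph}}
\newtheorem*{main}{Main Theorem}
\newtheorem*{technical}{Main Technical Theorem}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heps}{\widehat{\varepsilon}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\set}{set}

\begin{document}

\title{Continuous phase transitions without a critical exponent}
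\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an open set of translation invariant nearest-neighbor interactions on~$\Z^2$, with finitely many spin values and no hard constraints, having an isolated continuous phase transition at which the specific heat diverges but has no critical exponent. The lower and upper exponents can be any computable numbers $0\le\alpha_-\le\alpha_+\le1$. Taking them equal gives infinitely many critical exponents, each stable under all small nearest-neighbor perturbations.
\end{abstract}

\maketitle

\section{Introduction}

The theory of critical phenomena describes a continuous phase transition by its critical exponents. The most basic one is the exponent of the specific heat: if $P(\beta)$ is the pressure at inverse temperature~$\beta$ and the transition takes place at~$\beta_c$, then
\begin{equation}\label{e:alpha}
\alpha=\lim_{\beta\to\beta_c}\frac{\log P''(\beta)}{-\log|\beta-\beta_c|},
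\end{equation}
see for example~\cite{Fis67}. For translation invariant short-range interactions, the existence of this limit is a standing assumption of scaling theory. It is usually explained by the convergence of renormalization to a fixed point. It has been confirmed for exactly solvable models~\cite{Ons44,Bax82} and for some of their perturbations~\cite{Mas04}. As far as we know, it has been open whether it can fail for a finite-range interaction with finitely many spin values and finite energies.

We show that it fails already for nearest-neighbor interactions on the square lattice. In our examples the transition occurs at a positive temperature, there is no latent heat, the pressure is real analytic on both sides, and the specific heat tends to infinity. Nevertheless, the quotient in~\eqref{e:alpha} oscillates between two values that can be chosen in advance.

The examples need neither a symmetry nor any adjustment of the couplings: they form an open set. So the existence of critical exponents is not even a generic property of continuous phase transitions.

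\subsection{Statement of results}\label{ss:statements}
Let $\Sigma$ be a finite set and let $e_1,e_2$ be the standard basis of~$\Z^2$. A \emph{nearest-neighbor interaction} is a pair $\Phi=(\Phi_1,\Phi_2)$ of functions from $\Sigma\times\Sigma$ to~$\R$. These interactions form a vector space of dimension $2|\Sigma|^2$, which includes the external fields. For $\beta>0$ put
\[
Z_m(\beta):=\sum_{\xi\colon(\Z/m\Z)^2\to\Sigma}\exp\Big(-\beta\sum_{z}\sum_{j=1}^2\Phi_j(\xi_z,\xi_{z+e_j})\Big).
\]
The \emph{pressure} $P_\Phi(\beta):=\lim_{m\to\infty}m^{-2}\log Z_m(\beta)$ exists and is convex in~$\beta$. Throughout, $I:=(9/10,11/10)$. A real number is \emph{computable} if some algorithm approximates it to any requested precision.

\begin{main}
Let $0\le\alpha_-\le\alpha_+\le1$ be computable numbers. There are a finite set~$\Sigma$ and a nonempty open set~$\cU$ of nearest-neighbor interactions with the following property. For each $\Phi$ in~$\cU$ there is $\beta_c$ in~$I$ such that $P_\Phi$ is of class~$C^1$ on~$I$ and real analytic on $I\setminus\{\beta_c\}$, such that $P_\Phi''(\beta)\to+\infty$ as $\beta\to\beta_c$, and such that, as $\beta$ tends to~$\beta_c$ from either side,
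\[
\liminf\frac{\log P_\Phi''(\beta)}{-\log|\beta-\beta_c|}=\alpha_-
\quad\text{and}\quad
\limsup\frac{\log P_\Phi''(\beta)}{-\log|\beta-\beta_c|}=\alpha_+.
\]
\end{main}

Some restriction on $(\alpha_-,\alpha_+)$ is unavoidable. For a given~$\Sigma$, different pairs require disjoint open sets, so only countably many pairs can occur. The dimension is the lowest possible, since on~$\Z$ the pressure of a finite-range interaction is real analytic. Stacking independent planes gives interactions with the same pressure on~$\Z^d$ for every $d\ge3$; there we make no claim of openness.

The Main Theorem follows from a formula for the pressure that is exact up to $C^\infty$ terms, see~\S\ref{ss:technical}. The same formula gives stable transitions of arbitrarily high order.

\begin{coro}\label{c:high}
For every computable number $a>2$ that is not an integer, there is a nonempty open set of nearest-neighbor interactions~$\Phi$ for each of which there are $\beta_c$ in~$I$ and a polynomial~$T$ such that $P_\Phi$ is real analytic on $I\setminus\{\beta_c\}$ and
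\[
|P_\Phi(\beta)-T(\beta)|=|\beta-\beta_c|^{a+o(1)}\quad\text{as }\beta\to\beta_c.
\]
\end{coro}

\subsection{Notes and references}
For long-range interactions the pressure is known to be very flexible. Kucherenko and Quas realize essentially every convex function as the pressure of a continuous potential on a one-dimensional full shift~\cite{KucQua22}; see also~\cite{Isr79,ChaKucQua25,ArbBriReg26}. Those constructions have infinitely many coupling constants at their disposal. Among finite-range models, the eight-vertex model and its relatives have an exponent that varies continuously with the couplings~\cite{Bax82,Mas04}. There the exponent exists, and it is not stable under perturbations.

Chaotic renormalization trajectories were found on hierarchical lattices, which have no translation symmetry, in~\cite{McKBerKir82,DerEckErz83}. Watson, Onorati, and Cubitt obtain uncomputable trajectories for a translation invariant quantum system at zero temperature~\cite{WatOnoCub22}. For classical finite-range models, irregular behavior as the temperature tends to zero is studied in~\cite{GaySabTaa23}. At positive temperature, Mi\k{e}kisz and Taati construct quasicrystalline Gibbs states in dimension~$4$~\cite{MieTaa25}; see also~\cite{BalDavLinTho26} for a planar spin model that is stable under thermal noise and perturbations.

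The proof uses several known ideas. Tile sets that simulate one another through the recursion theorem, and the repair of small holes by redundancy, are due to Durand, Romashchenko, and Shen~\cite{DurRomShe12}, following G\'acs~\cite{Gac01}. Mi\k{e}kisz identified the control of pattern counts as the key to the stability of aperiodic ground states~\cite{Mie97}. We obtain such control with a version of the dual-rail encoding of circuit design. Contour models were renormalized by Gaw\k{e}dzki, Koteck\'y, and Kupiainen~\cite{GawKotKup87}; see also~\cite{KenRyc24}. Our singular series resembles the free energy of the Ising model on a Cayley tree~\cite{MulZit74}. We shape it by alternating two expansion rates along long stretches, a technique used by Coronel and Rivera-Letelier for the geometric pressure of quadratic maps~\cite{CorRiv15}.

\subsection{Strategy and organization}
The interaction favors a hierarchy of square blocks. Each block carries an Ising spin, which is either free or inherited from the block above it. The temperature acts on these spins as a magnetic field, and from level~$k$ to level~$k+1$ this field is multiplied by a number~$\mu_k$ that we can prescribe. If there were no defects, the pressure would be an explicit series. After the preliminaries in~\S\ref{s:preliminaries}, we introduce this series in~\S\ref{s:series}, state the Main Technical Theorem, and deduce the results above from it.

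The difficulty is that defects have positive density. They generate effective potentials, and a small potential added up over a large block would normally destroy the hierarchy. In~\S\ref{s:rules} we design the blocks so that the number of occurrences of every small pattern depends only on the spin of the block (Proposition~\ref{p:rules}). A local potential can then change only the field and an additive constant. In~\S\ref{s:renormalization} we use this to define an exact renormalization step under which the weights of defects decrease superlinearly (Proposition~\ref{p:step}). In~\S\ref{s:pressure} we iterate it and prove the Main Technical Theorem.

\section{Preliminaries}\label{s:preliminaries}

Distances are measured in the supremum norm, and rectangles have sides parallel to the axes. We fix
\[
r:=20,\qquad R:=200,\qquad D:=300.
\]

\subsection{Rules and windows}
A \emph{system of rules} is a finite alphabet together with a set of allowed $2\times2$ patterns. A pattern on a subset of~$\Z^2$ is \emph{admissible} if all the $2\times2$ patterns in it are allowed. A \emph{window} is an admissible pattern on $[-r,r]^2$. Two windows centered at given sites \emph{agree} if they coincide on their overlap. If the windows at two diagonally adjacent sites both agree with the window at a common nearest neighbor, then they agree with each other. If windows are given at all the sites of a rectangle and adjacent ones agree, then they are the restrictions of a single admissible pattern.

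\subsection{Cluster expansion}
We use the following special case of the theorem of Koteck\'y and Preiss~\cite{KotPre86}.

\begin{lemm}\label{l:KP}
Let $\cG$ be a finite set with a reflexive and symmetric relation, called incompatibility. Let $d\ge0$ and $\zeta\colon\cG\to\C$ be such that, for each~$G$, the sum of $|\zeta(G')|e^{1+d}$ over the~$G'$ incompatible with~$G$ is at most~$1$. Then
\[
\sum_{\substack{X\subset\cG\\ \text{pairwise compatible}}}\ \prod_{G\in X}\zeta(G)=\exp\Big(\sum_{\substack{\emptyset\ne X\subset\cG\\ \text{connected}}}\varphi(X)\Big),
\qquad|\varphi(X)|\le e^{-d|X|},
\]
where connectedness refers to the incompatibility graph. The number $\varphi(X)$ is a holomorphic function of $\zeta|_X$ that is real for real arguments, and $\varphi(\{G\})=\log(1+\zeta(G))$.
\end{lemm}

\subsection{Parameters}
For $k\ge2$ put $\ell_k:=2^{\lceil\log_2k\rceil^2}$ and $N_k:=k\ell_k$. A sequence of integers $(p_k)$ is \emph{suitable} if $p_k$ can be computed in time polynomial in $\log k$, and if $r<p_k\le\ell_k/4$ for all large~$k$. Given such a sequence and a large integer~$k_0$, put for $k\ge k_0$
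\[
\mu_k:=p_k^2,\qquad L_k:=\prod_{j=k_0}^{k-1}N_j,\qquad M_k:=\prod_{j=k_0}^{k-1}\mu_j,
\]
and
\[
\heps_k:=\exp(-1.1^k),\qquad H_k:=1.2^k,\qquad\eps_k:=\exp(-1.3^k).
\]
The numbers $N_k$, $\mu_k$, $\log L_k$, and $\log M_k$ are at most $\exp(O(\log^2k))$, uniformly in~$k_0$. So every fixed polynomial in them is $o(1.05^k)$. We use this without comment, and we take~$k_0$ so large that the resulting inequalities hold for all $k\ge k_0$.

\section{The singular series}\label{s:series}

\subsection{Main Technical Theorem}\label{ss:technical}
Given a suitable sequence and a large integer~$k_0$, define for real~$y$
\[
S(y):=\sum_{k=k_0}^{\infty}\Big(1-\frac{\mu_k}{N_k^2}\Big)\frac{\log\cosh(M_ky)}{L_k^2}.
\]
The factor in parentheses lies in $[1/2,1]$. Since $\sum_kM_k/L_k^2$ converges, $S$ is of class~$C^1$.

\begin{technical}
Let $(p_k)$ be a suitable sequence. For every sufficiently large~$k_0$ there are a finite set~$\Sigma$ and a nonempty open set~$\cU$ of nearest-neighbor interactions with the following property. For each $\Phi$ in~$\cU$ there are $\beta_c$ in~$I$ and $C^\infty$ functions $F,\eta\colon I\to\R$, with $\eta(\beta_c)=0$ and $\eta'>0$, such that $P_\Phi$ is real analytic on $I\setminus\{\beta_c\}$ and
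\[
P_\Phi=F+S\circ\eta\quad\text{on }I.
\]
\end{technical}

\subsection{Choosing the multipliers}
A computable number is the limit of a sequence of rational numbers whose $k$-th term is computed in time polynomial in $\log k$: produce better and better approximations during $\lceil\log_2k\rceil$ steps, and keep the last one.

\begin{proof}[Proof of the Main Theorem]
Put $\theta_\pm:=1/(2-\alpha_\pm)$, which lies in $[1/2,1]$. Let $\theta_k$ be the $k$-th approximation of~$\theta_+$ if $\lfloor\log_2\log_2k\rfloor$ is even, and that of~$\theta_-$ if it is odd. For large~$k$, let $p_k$ be the integer of $[\sqrt{2N_k},\ell_k/4]$ closest to $2^{\lfloor\theta_k\log_2\ell_k\rfloor}$. This defines a suitable sequence with $\log p_k/\log N_k=\theta_k+o(1)$. The number
\[
\Theta_k:=\frac{\log M_k}{\log L_k^2}=\frac{\sum_{j=k_0}^{k-1}\log p_j}{\sum_{j=k_0}^{k-1}\log N_j}
\]
is a weighted average of these quotients, in which the indices $j<\sqrt k$ have total weight tending to~$0$. Considering the integers $k=2^{2^i}$, we get $\liminf\Theta_k=\theta_-$ and $\limsup\Theta_k=\theta_+$.

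Suppose $M_k\le1/|y|<M_{k+1}$. The number $S''(y)$ is within a factor~$2$ of
\[
\sum_j(M_j/L_j)^2\cosh^{-2}(M_jy).
\]
The $k$-th term is at least $(M_k/L_k)^2/3$. Since $\mu_j\ge2N_j$, the sequence $M_j/L_j$ at least doubles at each step, so the terms with $j\le k$ add up to at most $2(M_k/L_k)^2$. Since $\cosh t\ge|t|$, the remaining ones add up to at most
\[
2y^{-2}L_{k+1}^{-2}\le2N_k^2(M_k/L_k)^2.
\]
Hence $S''(y)\to+\infty$ as $y\to0$. Using $\log N_k=o(\log M_k)$, we also get
\[
\frac{\log S''(y)}{-\log|y|}=2-\frac1{\Theta_k}+o(1).
\]
By the Main Technical Theorem, $P_\Phi$ is of class~$C^1$, and near~$\beta_c$ we have $P_\Phi''=(\eta')^2\cdot S''\circ\eta+O(1)$. As $|\eta(\beta)|$ is comparable to $|\beta-\beta_c|$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:high}]
Take $p_k=2^{\lfloor\theta_k\log_2\ell_k\rfloor}$, where $\theta_k$ is the $k$-th approximation of~$1/a$. Then $L_k^2=M_k^{a+o(1)}$ and $M_{k+1}=M_k^{1+o(1)}$. Let $n\ge1$ satisfy $2n<a<2n+2$, and let $g(t)$ be the difference between $\log\cosh t$ and its Taylor polynomial of degree~$2n$. The formula
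\[
\log\cosh t=\sum_{j\ge1}\log\Big(1+\frac{t^2}{\pi^2(j-1/2)^2}\Big)
\]
shows that $(-1)^ng(t)>0$ for $t\ne0$. So $(-1)^ng(t)$ is comparable to $\min\{t^{2n},t^{2n+2}\}$. Since $\sum_kM_k^{2n}/L_k^2$ converges, $S$ differs from a polynomial by a function whose modulus is comparable to
\[
\sum_kM_k^{-a+o(1)}\min\{(M_ky)^{2n},(M_ky)^{2n+2}\}=|y|^{a+o(1)}.
\]
Thus $P_\Phi$ differs from a $C^\infty$ function by a term of modulus $|\beta-\beta_c|^{a+o(1)}$. Take for~$T$ the Taylor polynomial of degree $\lfloor a\rfloor$ of that function.
\end{proof}

\section{A balanced hierarchy of rules}\label{s:rules}

From now on a suitable sequence is fixed. We construct systems of rules with alphabets~$A_k$ and sets of windows~$W_k$. Each letter has a \emph{sign} in $\{-,0,+\}$, and the sign of a window is that of its central letter. A pair $(b,\sigma)$ in $W_{k+1}\times\{-,+\}$ is \emph{valid} if the sign of~$b$ is $0$ or~$\sigma$.

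\begin{propalph}\label{p:rules}
There are such systems, defined for all large~$k$ and with $\log|A_k|=O(\log^2k)$, for which the following holds. Put $N:=N_k$. To each valid pair $(b,\sigma)$ there corresponds an admissible pattern $\hB(b,\sigma)$ over~$A_k$ on $[-D,N+D)^2$. Its restriction to $[0,N)^2$, called a \emph{block}, determines $(b,\sigma)$. Moreover:
\begin{enumerate}[1.]
\item \emph{Gluing.} If $b$ centered at~$0$ agrees with $b'$ centered at $z\in\{-1,0,1\}^2\setminus\{0\}$, then $\hB(b,\sigma)$ and the translate of $\hB(b',\sigma')$ by~$Nz$ coincide on their overlap. The letters of $\hB(b,\sigma)$ outside $[D,N-D)^2$ do not depend on~$\sigma$.
\item \emph{Decoding.} For each admissible pattern on $[-5N,5N]^2$ there is a coset of~$N\Z^2$ such that a square $z+[0,N)^2$ contained in $[-4N,4N]^2$ carries a block if and only if $z$ is in this coset. Each of these blocks is surrounded by the rest of the corresponding pattern~$\hB(b,\sigma)$, and the windows~$b$ of adjacent blocks agree.
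\item \emph{Signs.} The block of $(b,\sigma)$ has $\mu_k$ letters of sign~$\sigma$, and its other letters have sign~$0$. In an admissible pattern on a rectangle, each letter of nonzero sign lies in a $p_k\times p_k$ square whose intersection with the rectangle carries only letters of that sign. Some window consists of letters of sign~$0$.
\item \emph{Balance.} Call \emph{view at~$z$} the restriction of $\hB(b,\sigma)$ to $z+[-D,D]^2$, taken up to translation. The multiset of views at the sites of $[0,N)^2$ depends only on~$\sigma$.
\end{enumerate}
\end{propalph}

We first balance an abstract computation, then draw it with local rules, and finally choose the computation.

\subsection{Balanced circuits}
A \emph{state} is a quadruple $(a_W,a_E,c_S,c_N)$ in $\{0,1\}^2\times\F_3^2$, which we view as values on the four sides of a square. A \emph{type} consists of one of the horizontal conditions
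\[
\text{pass: }a_W=a_E,\quad\text{open: }a_W=0,\quad\text{close: }a_E=0,\quad\text{blank: }a_W=a_E=0,
\]
and one of the vertical conditions
\[
\add(\lambda)\colon\ c_N=c_S+\lambda a_W,\qquad\set(c,c')\colon\ c_S=c,\ c_N=c',
\]
with $\lambda,c,c'$ in~$\F_3$. There is one additional type~$\star$, whose conditions are pass and $\set(0,0)$. A \emph{circuit of size~$k$} is a $k\times k$ array of types with exactly one~$\star$. A \emph{solution} assigns to each entry a state satisfying its conditions, so that adjacent entries give the same value to their common side.

\begin{lemm}\label{l:circuit}
Consider at most $t$ linear equations modulo~$3$ in at most $t$ variables with values in $\{0,1\}$, a distinguished variable~$y_\star$, and a horizontal and a vertical list, each of at most $t$ ordered pairs of variables. If $k\ge100t$, then there is a circuit of size~$k$ whose solutions are in bijection with those of the equations, and such that:
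\begin{enumerate}[(a)]
\item The values on the boundary depend only on the listed variables. The east values for a solution~$y$ equal the west values for a solution~$y'$ if and only if $y_u=y'_v$ for each $(u,v)$ in the horizontal list. The same holds for north, south, and the vertical list.
\item At the entry~$\star$ we have $a_W=y_\star$.
\item The number of entries with a given type and a given state depends only on~$y_\star$.
\end{enumerate}
\end{lemm}

\begin{proof}
For each $(u,v)$ in the horizontal list, add an \emph{east} and a \emph{west} variable, with equations making them equal to $y_u$ and~$y_v$, respectively. Add \emph{north} and \emph{south} variables in the same way. Then give every variable~$y$ a twin~$\bar y$ of the same kind. For each equation $\sum\lambda_yy=d$ add the twin equation $\sum\lambda_y\bar y=\sum\lambda_y-d$, and finally add the equations $y+\bar y=1$. Each solution extends uniquely to the new variables.

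Reserve the bottom row, the top row, and a middle row. Give each variable its own row, except that an east variable shares a row with the corresponding west variable. Put the south variables below the middle row and all the others above it. Reserve the leftmost column, the rightmost column, two adjacent central columns, and a column for~$\star$. Give three columns, indexed by $c$ in~$\F_3$, to each equation, and three to each pair formed by a south variable and the corresponding north variable. Put the equations involving west variables to the left of the central columns, and all other triples to the right. At most $100t$ rows and columns are used.

In a row without a variable, the horizontal condition is blank. In the other rows it is pass, with the following exceptions. An unshared row has open in the leftmost column and close in the rightmost one. A shared row has close in the left central column and open in the right one. Thus each variable is carried by a horizontal stretch, and only the east and west variables reach the boundary.

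Column~$c$ of the equation $\sum\lambda_yy=d$ has $\set(0,c)$ at the bottom, $\set(c+d,0)$ at the top, $\add(\lambda_y)$ where it meets the stretch of~$y$, and $\add(0)$ elsewhere. So it enforces the equation. Column~$c$ of a south--north pair $(y^S,y^N)$ has $\set(c,c)$ in the middle row, $\add(-1)$ in the row of~$y^S$, $\add(1)$ in the row of~$y^N$, and $\add(0)$ elsewhere. So its boundary values are $c+y^S$ and $c+y^N$. All other columns have $\set(0,0)$ throughout. Place~$\star$ in the row of~$y_\star$. This gives the bijection, (a), and~(b).

To prove~(c), note that wherever a triple of columns has a condition $\add(\lambda)$, its three values~$c_S$ run through~$\F_3$. So the multiset of types and states in a blank row is constant. For the same reason, the multiset along the stretch of~$y$ is determined by the value of~$y$ and by the multiset of types along the stretch. Apart from~$\star$, the stretches of $y$ and~$\bar y$ have the same multiset of types, and one of them carries~$0$ while the other carries~$1$. Their joint contribution is therefore constant, except in the column of~$\star$, where it is determined by~$y_\star$.
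\end{proof}

\subsection{Drawing a circuit}\label{ss:drawing}
To impose a circuit by local rules, letters must know their position. On the other hand, a view that showed both a position and a value would spoil the balance. We keep the two kinds of information apart.

Fix a circuit of large size~$k$, and put $\ell:=\ell_k$ and $N:=k\ell$. Divide~$\Z^2$ into \emph{cells} $(i\ell,j\ell)+[0,\ell)^2$, with centers $(i\ell+\ell/2,j\ell+\ell/2)$. We index cells modulo~$k$, by $0\le i,j<k$. The horizontal and vertical lines through the centers are the \emph{wires}, and the sites within distance~$2D$ of a wire form a \emph{strip}. The squares where two strips meet are the \emph{crossings}. The pieces of strip between consecutive crossings are the \emph{channels}, and the squares left between the strips are the \emph{islands}.

Given a cell $(i,j)$, a type, and a state satisfying it, define a pattern on the $D$-neighborhood of the cell, called a \emph{drawing}, as follows. Each of the four half-wires issuing from the center carries the value of the corresponding side.
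\begin{itemize}
\item A crossing letter records the type and its position relative to the center. On a half-wire it also records the value, and at the center the whole state. If the type is~$\star$, then all the letters of the crossing also record~$a_W$.
\item A channel letter records the direction of the channel, its signed distance to the wire, and a \emph{flag}. On the wire it also records the value. The flag is raised exactly on the two cross-sections at distance $10D+i+kj$ to the east and to the north of the center.
\item An island letter records its position modulo~$N$ and a sign. If the type is~$\star$, the \emph{plate} is the $p_k\times p_k$ square in the southwest corner of the island to the northeast of the crossing. Its letters have sign~$+$ if $a_W=1$, and sign~$-$ if $a_W=0$.
\end{itemize}
All letters outside the plate have sign~$0$. For large~$k$, the raised flags and the plate are at distance more than~$2D$ from the boundary of the cell.

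Let $A_k$ be the set of all formal letters of these three kinds. It does not depend on the circuit, and we encode its elements by binary words of a fixed length $O(\log^2k)$. A $2\times2$ pattern containing an island letter is allowed if it occurs in a drawing of some cell with the type that the circuit assigns to that cell. A $2\times2$ pattern without island letters is allowed if it occurs in any drawing; these patterns form a finite list independent of~$k$.

For each solution of the circuit, the drawings of the $k^2$ cells of $[0,N)^2$ fit together into an admissible pattern on $[-D,N+D)^2$. We call it the \emph{picture} of the solution.

\begin{lemm}\label{l:drawing}
\begin{enumerate}[1.]
\item At distance at least $N/2$ from the boundary, an admissible pattern on $[-5N,5N]^2$ is a translate of a union of drawings of consecutive cells. Their types are those of the circuit, and adjacent states have the same value on their common side.
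\item The multiset of views of the picture of a solution at the sites of $[0,N)^2$ is determined by the number of entries with each type and state.
\end{enumerate}
\end{lemm}

\begin{proof}
\partn{1}
The following implications are read from the allowed patterns, and each involves only sites within distance~$\ell$. An island letter forces its whole island, with consistent positions, and a crossing letter forces its whole crossing, with a single type. A channel letter forces its whole cross-section, with a single flag, and an island letter at each end. A corner of an island forces a crossing diagonally across from it, and conversely. A side of an island forces a channel along it.

So, away from the boundary, the pattern is a grid of period~$\ell$ made of islands, channels, and crossings. The positions recorded by an island prescribe the types of the adjacent crossings and the flags of the adjacent channels. Each channel has one flagged cross-section, whose location determines $i+kj$ and hence $(i,j)$. The islands on the two sides of a channel therefore record consistent positions. Finally, values are constant along a wire from one center to the next, and the value~$a_W$ of a crossing of type~$\star$ is passed to the whole plate through its corner.

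\partn{2}
The view at a site of a cell is contained in the drawing of that cell. A view that meets no wire is determined by its position and by the state of the entry~$\star$. A view that meets a wire is contained in a strip, so it contains no island letter. Inside the strips, the drawing depends on $(i,j)$ only through the location of the flags. The flags are far from the crossing and from the boundary of the cell, so moving them only permutes the views. Thus the multiset of those views in a cell that meet a wire is determined by the type and the state of the cell.
\end{proof}

\subsection{Proof of Proposition~\ref{p:rules}}
Let $\mathsf{M}$ be a Turing machine. For large~$k$, consider its computation table during $\lfloor k^{1/3}\rfloor$ steps on the input $(k,b,\sigma)$. Here $b$ is an array, indexed by $[-r,r]^2$, of binary words of the length used to encode~$A_{k+1}$, and $\sigma$ is one bit, with $1$ standing for~$+$. As in the Cook--Levin theorem~\cite{Sip13}, this table is computed by a regular array of $O(k^{2/3})$ gates NOT and AND. We express $z=1-x$ directly, and $z=xy$ by
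\[
x+y=u+2z,\qquad u+z+u'=1\pmod3,
\]
where the auxiliary bits $u$ and~$u'$ are uniquely determined. Requiring acceptance, we obtain equations whose solutions correspond bijectively to the pairs $(b,\sigma)$ accepted in time.

Apply Lemma~\ref{l:circuit} with $y_\star=\sigma$, and with the lists expressing that two arrays~$b$ centered at nearest neighbors coincide on their overlap. By~\S\ref{ss:drawing}, the resulting circuit defines a system of rules $\mathcal{R}_k(\mathsf{M})$ on~$A_k$. Number the variables and equations by their location in the computation table. Then each coefficient, and so each entry of the circuit, is obtained from its indices by elementary arithmetic. Hence one algorithm, given a description of~$\mathsf{M}$, decides whether a $2\times2$ pattern is allowed in $\mathcal{R}_k(\mathsf{M})$. For fixed~$\mathsf{M}$ it runs in time polynomial in $\log k$. Note that it never runs~$\mathsf{M}$.

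By the construction in Kleene's recursion theorem~\cite{Sip13}, there is a machine~$\mathsf{M}$ that on input $(k,b,\sigma)$ first writes its own description. It then uses the algorithm above, and accepts precisely when $b$ encodes a window of $\mathcal{R}_{k+1}(\mathsf{M})$ of sign $0$ or~$\sigma$. Its running time is polynomial in $\log k$, and so less than $\lfloor k^{1/3}\rfloor$ for large~$k$. We use the rules $\mathcal{R}_k(\mathsf{M})$ for this machine. The solutions of the circuit of size~$k$ then correspond to the valid pairs, and we let $\hB(b,\sigma)$ be their pictures.

Part~1 follows from Lemma~\ref{l:circuit}(a). Part~2 follows from the same statement and part~1 of Lemma~\ref{l:drawing}; the coset is read from the island letters. Part~3 follows from the definition of the plate, because adjacent letters of a plate have the same sign. A window inside an island and away from the plate has only letters of sign~$0$. Part~4 follows from Lemma~\ref{l:circuit}(c) and part~2 of Lemma~\ref{l:drawing}. \qed

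\section{Renormalization}\label{s:renormalization}

We never rescale the lattice. Tiles of level~$k$ are large squares that may sit at any integer position, so all our constructions commute with all translations.

\subsection{Contour models}
Fix $k\ge k_0$, put $L:=L_k$, and consider a torus $(\R/m\Z)^2$ with $m\ge1000L$. A \emph{$k$-tile} is a closed square of side~$L$ with integer vertices, labeled by a window in~$W_k$. Its sign is that of its window. A \emph{$k$-configuration} is a set~$\omega$ of $k$-tiles satisfying the following \emph{matching condition}: if two distinct tiles are at distance less than~$L$, then their squares differ by~$Lz$ for some $z$ in $\{-1,0,1\}^2\setminus\{0\}$, and their windows, centered at $0$ and~$z$, agree.

Let $U(\omega)$ be the closure of the complement of the tiles. Its connected components are the \emph{holes}. The \emph{contour}~$\gamma$ of a hole~$Y$ consists of $Y$ and the tiles touching it. Its \emph{size} $\|\gamma\|$ is the least number of squares of side~$rL$ needed to cover~$Y$.

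A half-open square of side~$L$ contains the lower left vertex of at most one tile. So a union of $n$ squares of side~$L$ meets at most $9n$ tiles, and the number of possibilities for the set of these tiles is at most
\begin{equation}\label{e:count}
(1+L^2|W_k|)^{9n}.
\end{equation}

\begin{lemm}\label{l:holes}
Distinct holes are at distance at least~$L$, and a tile at distance less than~$L$ from a hole touches it.
\end{lemm}

\begin{proof}
Let $O$ be an open square of side less than~$L$. The tiles meeting~$O$ belong to one grid of mesh~$L$, and the squares of this grid that meet~$O$ have a common point in~$O$. The set $U(\omega)\cap O$ is the trace on~$O$ of those squares that are not tiles. If it is nonempty, it is therefore connected and touches every tile meeting~$O$.
\end{proof}

A \emph{$k$-model}~$\cM$ consists of complex numbers $w_-$ and~$w_+$, and a complex number $\rho(\gamma)$ for each contour on each of our tori. We require $\rho$ to be translation invariant, and independent of~$m$ on contours whose hole fits in a square of side $m/2$. Put $w_0:=1$ and
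\[
\wt(\omega):=\prod_{t\in\omega}w_{\operatorname{sign}(t)}\prod_{\gamma\text{ contour of }\omega}\rho(\gamma),
\qquad
Z_m(\cM):=\sum_\omega\wt(\omega).
\]
The model is \emph{free with field~$h$} if
\[
|\operatorname{Im}h|\le1,\qquad w_\pm=\frac{e^{\pm h}}{2\cosh h},\qquad|\rho(\gamma)|\le\eps_k^{\|\gamma\|}.
\]
In this case $e^{-2|h|}/2\le|w_\pm|\le2$. The model is \emph{frozen with sign~$\sigma$} if
\[
w_{-\sigma}=0,\qquad w_\sigma=e^g\text{ with }|g|\le\heps_k,\qquad|\rho(\gamma)|\le\heps_k^{\,\|\gamma\|}.
\]
For such a model we discard all configurations and contours containing a tile of sign~$-\sigma$.

A model is \emph{positive} if $w_\pm$ and~$\rho$ are nonnegative. To bound partition functions from below, we keep track of one more property. A positive model \emph{has $\sigma$-seams} if $w_\sigma>0$ and, for every large~$m$, there is a configuration without tiles of sign~$-\sigma$ and with a single hole, such that this hole contains the two coordinate circles of the torus, lies within distance~$O(1)$ of them, and has $\rho\ge e^{-O(m)}$. The implied constants may depend on the model.

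Define
\[
\psi_k(h):=\log(2\cosh\mu_kh)-\mu_k\log(2\cosh h).
\]

\begin{propalph}\label{p:step}
Let $k_0$ be large and $k\ge k_0$. Let $\cM$ be a $k$-model that is either frozen, or free with $|h|\le7H_k$ and $|\operatorname{Im}\mu_kh|\le1/2$. Put $\eps:=\heps_k$ in the first case and $\eps:=\eps_k$ in the second. Then there are a $(k+1)$-model~$\cM'$ and a number~$c$ such that, for $m\ge1000L_{k+1}$,
\begin{equation}\label{e:step}
Z_m(\cM)=\exp\big(m^2(cL_{k+1}^{-2}-\tau)\big)Z_m(\cM'),
\end{equation}
where $\tau\in[0,\sqrt\eps\,]$ depends on $k$, $m$, and~$\eps$, but not otherwise on~$\cM$. Moreover:
\begin{enumerate}[1.]
\item If $\cM$ is free, then $\cM'$ is free, its field satisfies $|h'-\mu_kh|\le\sqrt\eps$, and $|c-\psi_k(h)|\le\sqrt\eps$.
\item If $\cM$ is frozen, then $\cM'$ is frozen with the same sign, and $|c|\le\sqrt\eps$.
\item If $\cM$ depends holomorphically on a parameter, then so do $\cM'$ and~$c$. If $\cM$ is positive, then $\cM'$ is positive and $c$ is real. If $\cM$ has $\sigma$-seams, then so does~$\cM'$.
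\end{enumerate}
\end{propalph}

The proof occupies the next three subsections. In them we write $N:=N_k$, $\mu:=\mu_k$, $L':=NL$, and $\Lambda:=-\log\eps$. Every fixed polynomial in $N$, $\log L$, and $\log|W_k|$ is $o(\Lambda)$. In the free case this remains true after multiplying by~$H_k$.

\subsection{Summing over small defects}
A \emph{cluster} of~$\omega$ is a class of points of $U(\omega)$ that can be joined by chains in $U(\omega)$ with steps of length at most~$RL$. A \emph{flaw} is a cluster of diameter at most~$rL$. A configuration without flaws is \emph{reduced}.

\begin{lemm}\label{l:repair}
Let $G$ be a flaw of~$\omega$ and let $Q$ be the smallest rectangle containing it. There is a unique way of replacing the tiles contained in~$Q$ that gives a configuration covering~$Q$. It is determined by the tiles outside~$Q$ within distance $(2r+1)L$ of~$Q$. If $\omega$ has no tile of a given nonzero sign, then neither does the new configuration.
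\end{lemm}

\begin{proof}
The points outside~$Q$ within distance $(R-r)L$ of~$Q$ form a connected set disjoint from $U(\omega)$. So this set is covered by tiles from a single grid, and every square of the grid that meets its interior is a tile. By minimality, $Q$ is a union of squares of this grid. We regard these squares as sites, so that $Q$ is a rectangle with at most $r$ sites on each side.

Let $z$ be a site within distance~$r$ of~$Q$. The sites outside~$Q$ whose windows contain~$z$ form the set $(z+[-r,r]^2)\setminus Q$, which is nonempty and connected. So all these windows give the same letter to~$z$. Each $2\times2$ square within distance~$r$ of~$Q$ is contained in the window of some site outside~$Q$, so the resulting pattern is admissible. Its windows give the required tiles, and no other choice agrees with the surrounding ones. Finally, since $p_k>r$, part~3 of Proposition~\ref{p:rules} shows that a letter of nonzero sign in~$Q$ forces a letter of the same sign at a site adjacent to~$Q$ and outside it.
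\end{proof}

Distinct flaws are at distance more than~$RL$, so they can be repaired independently. Repairing all of them gives a reduced configuration, with the other contours unchanged.

Let $\cG$ be the set of all subsets of the torus that are flaws of some $k$-configuration. Call two of them incompatible if they are at distance at most~$RL$. For $\omega$ reduced and $G$ in~$\cG$, with rectangle~$Q$, put
\[
\zeta(G,\omega):=\sum_{\widetilde\omega}\ \prod_{\gamma\text{ in }G}\rho(\gamma)\prod_{t\in\widetilde\omega,\ t\subset Q}w_{\operatorname{sign}(t)}\prod_{t\in\omega,\ t\subset Q}w_{\operatorname{sign}(t)}^{-1}.
\]
The sum is over the configurations~$\widetilde\omega$ whose only flaw is~$G$ and whose repair is~$\omega$, and $\gamma$ runs over their contours with hole in~$G$. In the frozen case there is no division by zero, and by the last assertion of Lemma~\ref{l:repair} no configuration is lost. Grouping configurations by their repair, we get
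\begin{equation}\label{e:gas}
Z_m(\cM)=\sum_{\omega\text{ reduced}}\wt(\omega)\sum_{\substack{X\subset\cG\\ \text{pairwise compatible}}}\ \prod_{G\in X}\zeta(G,\omega).
\end{equation}

The number $\zeta(G,\omega)$ depends only on the tiles within distance $(R+1)L$ of~$G$, and it vanishes unless $Q$ is a union of tiles of~$\omega$. By~\eqref{e:count}, it is a sum of $e^{o(\Lambda)}$ terms, each of modulus at most $e^{o(\Lambda)}\eps$. So $|\zeta|\le\eps^{0.9}$. Again by~\eqref{e:count}, a square of side~$L$ meets $e^{o(\Lambda)}$ elements of~$\cG$. Hence Lemma~\ref{l:KP} applies with $d=0.85\Lambda$, and gives coefficients $\varphi(X,\omega)$.

We treat separately the sets~$X$ with one element. For a tile~$t$ of~$\omega$, let $v(t,\omega)$ be the sum of $\log(1+\zeta(G,\omega))$ over the~$G$ whose rectangle has the same lower left vertex as~$t$. It depends only on the tiles within distance $(R+r+1)L$ of~$t$, and
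\begin{equation}\label{e:v}
N^2|v(t,\omega)|\le\eps^{0.8}.
\end{equation}

A \emph{mark} is a connected subset~$X$ of~$\cG$ with at least two elements. We also regard it as the union of its elements. A square of side~$L$ meets at most $e^{o(\Lambda)n}$ marks with $n$ elements, so
\begin{equation}\label{e:marks}
\sum_{X\text{ meeting a given square of side }L}\eps^{0.1|X|}\le1.
\end{equation}
Put
\[
u(X,\omega):=\exp\big(\varphi(X,\omega)+\eps^{0.85|X|}\big)-1,
\qquad
\tau:=m^{-2}\sum_{X\text{ mark}}\eps^{0.85|X|}.
\]
Then $|u(X,\omega)|\le\eps^{0.8|X|}$ and $0\le\tau\le\sqrt\eps$. For a positive model we have $v\ge0$ and, thanks to the term added to~$\varphi$, also $u\ge0$. Expanding $\prod_X(1+u(X,\omega))$, we can rewrite~\eqref{e:gas} as
\begin{equation}\label{e:marked}
Z_m(\cM)=e^{-m^2\tau}\sum_{\omega\text{ reduced}}\ \sum_{\cX}\wt(\omega)\prod_{t\in\omega}e^{v(t,\omega)}\prod_{X\in\cX}u(X,\omega),
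\end{equation}
where $\cX$ runs over all sets of marks.

\subsection{Passing to the next level}
Fix a pair $(\omega,\cX)$ as in~\eqref{e:marked}, and let $K$ be the union of $U(\omega)$ and the marks in~$\cX$. A \emph{block of~$\omega$} is an $N\times N$ array of its tiles whose labels are the windows of some $\hB(b,\sigma)$ at the sites of $[0,N)^2$. It is \emph{clean} if its distance to~$K$ is more than~$6L'$. Replace each clean block by the $(k+1)$-tile with the same support and with label~$b$. Call the set~$\omega'$ of these tiles the \emph{image} of $(\omega,\cX)$.

\begin{lemm}\label{l:image}
The image~$\omega'$ is a $(k+1)$-configuration. Each cluster of~$\omega$ and each mark in~$\cX$ is contained in a hole of~$\omega'$. Each hole~$Y'$ of~$\omega'$ lies within distance~$7L'$ of $K\cap Y'$, and its contour~$\gamma'$ satisfies
\begin{equation}\label{e:doubling}
2\|\gamma'\|\le\sum_{\gamma\text{ in }Y'}\|\gamma\|+\sum_{X\in\cX,\ X\subset Y'}|X|,
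\end{equation}
where $\gamma$ runs over the contours of~$\omega$ with hole in~$Y'$.
\end{lemm}

\begin{proof}
Around a clean block, the tiles of~$\omega$ define an admissible pattern to which part~2 of Proposition~\ref{p:rules} applies. This gives the matching condition for~$\omega'$. It shows in the same way that every point at distance more than~$7L'$ from~$K$ lies in a clean block.

Each point of~$K$ is the center of a ball of radius larger than~$6L'$ contained in a hole of~$\omega'$. This proves the second assertion. A point of~$Y'$ is within distance~$7L'$ of some point of~$K$, and so at distance less than~$L'$ from the hole containing that point. By Lemma~\ref{l:holes}, this hole is~$Y'$.

Let $n$ be the right-hand side of~\eqref{e:doubling}. Cover each hole of~$\omega$ in~$Y'$ by $\|\gamma\|$ squares of side~$rL$, and each element of each mark in~$Y'$ by one such square. Consider the graph whose vertices are these $n$ squares, counted with multiplicity, two being adjacent if they are at distance at most~$RL$. It has no isolated vertex, because no cluster of~$\omega$ is a flaw and each mark is connected with at least two elements. In such a graph, a maximal independent set and its complement are both dominating sets. So there is a dominating set with at most $n/2$ vertices. It follows that $K\cap Y'$ is covered by at most $n/2$ squares of side $(3r+2R)L\le L'$. Then $Y'$ is covered by at most $n/2$ squares of side $15L'\le rL'$.
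\end{proof}

Now fix a $(k+1)$-configuration~$\omega'$. Given a contour~$\gamma'$ of~$\omega'$ with hole~$Y'$, a \emph{filling} of~$\gamma'$ consists of a set of $k$-tiles contained in~$Y'$ and a set of marks contained in~$Y'$, subject to the conditions below. In them, $U$ is the closure of the part of~$Y'$ not covered by these tiles, and $K'$ is the union of $U$ and these marks.
\begin{enumerate}[(a)]
\item These tiles, together with those in the blocks of the $(k+1)$-tiles touching~$Y'$, satisfy the matching condition.
\item The set~$K'$ is at distance more than~$6L'$ from the $(k+1)$-tiles touching~$Y'$.
\item The set~$U$ has no flaw.
\item No block formed by these tiles is at distance more than~$6L'$ from~$K'$.
\end{enumerate}
The block of a $(k+1)$-tile of sign~$0$ depends on a choice of~$\sigma$. By part~1 of Proposition~\ref{p:rules}, condition~(a) does not. So the set of fillings depends only on~$\gamma'$.

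\begin{lemm}\label{l:fillings}
The pairs $(\omega,\cX)$ with image~$\omega'$ correspond bijectively to the independent choices of a filling of each contour of~$\omega'$, and of a sign~$\sigma$ making $(b,\sigma)$ valid for each tile of~$\omega'$, where $b$ is its label.
\end{lemm}

\begin{proof}
A tile of~$\omega$ that is not part of a clean block is contained in $U(\omega')$, and so in a single hole. Thus a pair with image~$\omega'$ determines signs and fillings, and is determined by them.

Conversely, assemble any signs and fillings into a pair $(\omega,\cX)$. The matching condition for~$\omega$ follows from~(a), from part~1 of Proposition~\ref{p:rules}, and from Lemma~\ref{l:holes} applied to~$\omega'$. The boundary of a hole~$Y'$ is covered by tiles touching it, so by~(b) the set $K\cap Y'$ is at distance more than~$6L'$ from the complement of~$Y'$. This has three consequences. No cluster of~$\omega$ meets two holes of~$\omega'$, so $\omega$ is reduced by~(c). The blocks of the tiles of~$\omega'$ are clean. Finally, a block contained in~$Y'$ is clean exactly when its distance to $K\cap Y'$ is more than~$6L'$. By Lemma~\ref{l:image} clean blocks do not overlap, so any further clean block would be contained in a hole of~$\omega'$, contradicting~(d).
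\end{proof}

\subsection{Proof of Proposition~\ref{p:step}}
We group the terms of~\eqref{e:marked} by their image.

\partn{1}
Consider a clean block with data $(b,\sigma)$, and a tile~$t$ in it. By part~2 of Proposition~\ref{p:rules}, the letters around the block are those of $\hB(b,\sigma)$. Since $R+2r+2\le D$, the number $v(t,\omega)$ is a function of the view of $\hB(b,\sigma)$ at~$t$. By translation invariance this function is the same for all tiles, and it does not depend on~$m$. So by part~4 of Proposition~\ref{p:rules}, the sum of $v(t,\omega)$ over the block is a number~$V_\sigma$ that does not depend on~$b$. By~\eqref{e:v} we have $|V_\sigma|\le\eps^{0.8}$. By part~3, the block contributes the factor $w_\sigma^\mu e^{V_\sigma}$ to~\eqref{e:marked}.

In the free case put
\[
h':=\mu h+\frac{V_+-V_-}{2},\qquad
c:=\frac{V_++V_-}{2}+\log(2\cosh h')-\mu\log(2\cosh h),
\]
and $w'_\pm:=e^{\pm h'}/(2\cosh h')$. In the frozen case put $c:=\mu g+V_\sigma$, $w'_\sigma:=1$, and $w'_{-\sigma}:=0$. The estimates on $h'$ and~$c$ in the proposition follow, using that $|\tanh|\le2$ on the strip $|\operatorname{Im}h|\le1$. In both cases a block with sign~$\sigma$ contributes $e^cw'_\sigma$, and $w'_++w'_-=1=w'_0$. So after summing over the valid signs, each tile~$t'$ of~$\omega'$ contributes $e^cw'_{\operatorname{sign}(t')}$.

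\partn{2}
For a contour~$\gamma'$ with hole~$Y'$, define
\begin{equation}\label{e:new}
\rho'(\gamma'):=e^{-c\area(Y')/L'^2}\sum_{\text{fillings}}\ \prod_tw_{\operatorname{sign}(t)}e^{v(t,\omega)}\prod_\gamma\rho(\gamma)\prod_Xu(X,\omega),
\end{equation}
where the products run over the tiles, contours, and marks of the filling. We check that each term is determined by $\gamma'$ and the filling. For $\rho$ and~$u$ this follows from~(b). By Lemma~\ref{l:holes}, the tiles on which $v(t,\omega)$ depends are in~$Y'$ or in blocks touching~$Y'$. In the latter case only letters within distance~$D$ of the boundary of the block are involved, and these do not depend on~$\sigma$.

The weights~$\rho'$ inherit the invariance properties of~$\rho$, so we have defined a $(k+1)$-model~$\cM'$. The areas of the tiles and holes of~$\omega'$ add up to~$m^2$. Hence~\eqref{e:step} follows from~\eqref{e:marked} and Lemma~\ref{l:fillings}.

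\partn{3}
Put $n:=\|\gamma'\|$. By~\eqref{e:doubling}, each filling satisfies
\[
\prod_\gamma|\rho(\gamma)|\prod_X|u(X,\omega)|\le\eps^{1.4n}\prod_X\eps^{0.1|X|}.
\]
The hole~$Y'$ is covered by $r^2N^2n$ squares of side~$L$. So by~\eqref{e:marks}, the sum of the last product over all sets of marks in~$Y'$ is at most $\exp(r^2N^2n)$. By~\eqref{e:count} there are $e^{o(\Lambda)n}$ choices for the tiles, and the product over the tiles in~\eqref{e:new} has modulus at most $3^{r^2N^2n}$. Finally, $|c|=o(\Lambda)$ and $\area(Y')\le r^2L'^2n$. Therefore
\[
|\rho'(\gamma')|\le e^{o(\Lambda)n}\eps^{1.4n}\le\eps^{1.3n}.
\]
Since $\eps_k^{1.3}=\eps_{k+1}$ and $\heps_k^{\,1.3}\le\heps_{k+1}$, this proves parts 1 and~2.

\partn{4}
Holomorphy and positivity are clear from the formulas. Suppose that $\cM$ has $\sigma$-seams, and let $\omega$ be a configuration as in the definition, with contour~$\gamma$. It is reduced. The image of $(\omega,\emptyset)$ has no tile of sign~$-\sigma$. By Lemma~\ref{l:image} it has a single hole, which contains that of~$\omega$ and lies within distance~$7L'$ of it. This hole has area~$O(m)$. Keeping only the corresponding term in~\eqref{e:new}, we get $\rho'(\gamma')\ge e^{-O(m)}\rho(\gamma)$. So $\cM'$ has $\sigma$-seams. \qed

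\subsection{Large fields}
Once the field is large, tiles of the wrong sign can be treated as defects.

\begin{lemm}\label{l:freeze}
Let $\cM$ be a free $k$-model with $\sigma\operatorname{Re}h\ge H_k$. Then there is a $k$-model~$\widehat\cM$, frozen with sign~$\sigma$, such that $Z_m(\widehat\cM)=Z_m(\cM)$ for all~$m$. It depends holomorphically on~$\cM$, and it has $\sigma$-seams if $\cM$ does.
\end{lemm}

\begin{proof}
We have $|\log w_\sigma|\le\heps_k$ and $|w_{-\sigma}|\le e^{-H_k}$. Group the configurations according to the result of deleting their tiles of sign~$-\sigma$. By Lemma~\ref{l:holes}, the deleted tiles can be chosen independently in the different holes of the result. For a contour~$\widehat\gamma$ of the result, let $\widehat\rho(\widehat\gamma)$ be the sum, over the choices in its hole, of $w_{-\sigma}^j\prod_\gamma\rho(\gamma)$. Here $j$ is the number of deleted tiles, and $\gamma$ runs over the original contours in the hole. Keeping~$w_\sigma$, we obtain a model with the same partition functions.

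Since $\|\widehat\gamma\|\le j+\sum_\gamma\|\gamma\|$, each term has modulus at most $\exp(-H_k\|\widehat\gamma\|)$. By~\eqref{e:count} there are $\exp(o(H_k)\|\widehat\gamma\|)$ terms, so the new model is frozen. If $\cM$ is positive, the term with $j=0$ gives $\widehat\rho\ge\rho$, which proves the last assertion.
\end{proof}

\section{Estimating the pressure function}\label{s:pressure}

Fix a large~$k_0$. In this section we use the variable
\[
x:=\tfrac12(\beta-1)\log2,
\]
and we write $P(x)$ for $P_\Phi(\beta)$. The interval~$I$ corresponds to a neighborhood of~$0$ contained in $J:=[-1/20,1/20]$.

\subsection{The interactions}
Let $\Sigma$ be the set of pairs $(b,i)$ with $b$ in~$W_{k_0}$ and $i$ in $\{0,1,2\}$, where $i=0$ is excluded if $b$ has sign~$-$, and $i=1,2$ are excluded if $b$ has sign~$+$. Put $E(b,0):=0$ and $E(b,1):=E(b,2):=\log2$. If $w_\pm$ are the weights of a free model with field~$x$, then
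\begin{equation}\label{e:site}
\sum_ie^{-\beta E(b,i)}=(1+e^{-2x})\,w_{\operatorname{sign}(b)}.
\end{equation}
For $\xi$ and~$\xi'$ in~$\Sigma$, let $a_j(\xi,\xi')$ be~$1$ if their windows agree when centered at $0$ and~$e_j$, and~$0$ otherwise. For a large constant~$C$, define
\[
\Phi^*_j(\xi,\xi'):=\tfrac14\big(E(\xi)+E(\xi')\big)+C\big(1-a_j(\xi,\xi')\big).
\]

\begin{lemm}\label{l:start}
If $C$ is large, then there is an open neighborhood~$\cU$ of~$\Phi^*$ with the following property. For each $\Phi$ in~$\cU$ there are a function $f_*(x)$ and a free $k_0$-model $\cM_{k_0}(x)$ with field~$x$, both holomorphic on $|\beta-1|<1/2$, such that
\[
Z_m(\beta)=e^{m^2f_*(x)}Z_m(\cM_{k_0}(x)).
\]
For real~$x$, the number $f_*(x)$ is real and the model has $\sigma$-seams for both signs~$\sigma$.
\end{lemm}

\begin{proof}
Put $\delta:=(\eps_{k_0}/(4|\Sigma|))^2$ and $\kappa:=(1+\delta/2)^{-1}$. Define $\delta_j(\xi,\xi')$ by
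\[
e^{-\beta\Phi_j(\xi,\xi')}=\kappa\,e^{-\beta(E(\xi)+E(\xi'))/4}\big(a_j(\xi,\xi')+\delta_j(\xi,\xi')\big).
\]
If $C$ is large and $\cU$ is small, then $|\delta_j|\le\delta$ on the disk, and $\delta_j>0$ for real~$\beta$. Expand the product over the edges of the factors $a_j+\delta_j$. In each term, remove the endpoints of the edges where $\delta_j$ is chosen, and regard the remaining sites as tiles of side $L_{k_0}=1$. In a nonzero term, the window of a remaining site agrees with those of its four nearest neighbors. So the remaining sites form a $k_0$-configuration.

Sum over~$i$ at the remaining sites using~\eqref{e:site}. The sums over the spins and the chosen edges in different holes are independent. For a hole with $n$ sites, let $\rho(\gamma)$ be this sum divided by $(1+e^{-2x})^n$. This gives the identity, with $f_*(x)=\log(1+e^{-2x})+2\log\kappa$. At least $n/2$ edges are chosen in the hole, out of at most~$2n$, and $|1+e^{-2x}|\ge1$. So
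\[
|\rho(\gamma)|\le(4|\Sigma|)^n\delta^{n/2}\le\eps_{k_0}^{\|\gamma\|}.
\]

To find seams, start with a window of high level whose letters have sign~$0$. Repeatedly replace each window~$b$ of the current pattern by the block of $(b,\sigma)$. By parts 1 and~3 of Proposition~\ref{p:rules}, this gives arbitrarily large admissible square patterns over~$A_{k_0}$ without letters of sign~$-\sigma$. Place an $m\times m$ array of windows from such a pattern on the torus, and remove its first and last rows and columns. The resulting contour has $\rho\ge e^{-O(m)}$, as is seen from the term in which all the edges inside the hole are chosen.
\end{proof}

From now on $\Phi$ is a fixed element of~$\cU$.

\subsection{The critical point}
Put $d_k:=1/(4M_{k+1})$. We construct by induction real numbers~$x_k$, starting with $x_{k_0}=0$, and free $k$-models $\cM_k(x)$ with fields $h_k(x)$. Let
\[
J_k:=\{x\in J:|x-x_k|\le4H_k/M_k\},
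\]
and let $\Omega_k$ be the open $d_k$-neighborhood of~$J_k$ in~$\C$, for the usual distance. The induction hypothesis is that $\cM_k$ is holomorphic on~$\Omega_k$, that $h_k(x_k)=0$, and that on~$\Omega_k$
\begin{equation}\label{e:derivative}
\Big|\frac1{M_k}\frac{dh_k}{dx}-1\Big|\le8\sum_{j=k_0}^{k-1}\sqrt{\eps_j}\le\frac12.
\end{equation}
For $k=k_0$ it is given by Lemma~\ref{l:start}.

Suppose it holds for~$k$. On~$\Omega_k$ we then have $|h_k|\le7H_k$ and $|\operatorname{Im}\mu_kh_k|\le1/2$. So Proposition~\ref{p:step} gives $\cM_{k+1}(x)$ and a function $c_k(x)$, holomorphic on~$\Omega_k$. The function
\[
q_k:=(h_{k+1}-\mu_kh_k)/M_{k+1}
\]
is bounded there by $\sqrt{\eps_k}/M_{k+1}$. By Cauchy's estimate, $|q_k'|\le8\sqrt{\eps_k}$ on the $(d_k/2)$-neighborhood of~$J_k$, so \eqref{e:derivative} holds for $k+1$ on that neighborhood. It follows that $h_{k+1}$ has a real zero~$x_{k+1}$ with
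\[
|x_{k+1}-x_k|\le2\sqrt{\eps_k}/M_{k+1}.
\]
In particular all the~$x_k$ stay close to~$0$, and $J_{k+1}\subset J_k$. Since $d_{k+1}\le d_k/2$, the induction is complete.

Put $x_c:=\lim_kx_k$, and let $\beta_c$ be the corresponding point of~$I$. We have $|x_c-x_k|\le1/M_k$. So the interval
\[
J_k^*:=\{x\in J:|x-x_c|\le3H_k/M_k\}
\]
is contained in~$J_k$. These intervals decrease from $J_{k_0}^*=J$ to $\{x_c\}$.

By a diagonal argument, choose a sequence of values of~$m$ tending to infinity along which the numbers~$\tau$ in Proposition~\ref{p:step} converge for every~$k$, in the free and in the frozen case. Denote the limits by $\tau_k$ and~$\widehat\tau_k$. They do not depend on~$x$. Put
\[
f_k:=c_kL_{k+1}^{-2}-\tau_k.
\]

\begin{lemm}\label{l:expansion}
For each $x$ in $J_k^*\setminus J_{k+1}^*$, the function $P-f_*-\sum_{j=k_0}^kf_j$ extends holomorphically to the disk of radius $d_k/2$ centered at~$x$, and its modulus there is at most $\sqrt{\heps_k}$.
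\end{lemm}

\begin{proof}
By~\eqref{e:derivative} we have $|h_{k+1}(x)|\ge(3H_{k+1}-1)/2$, and $h_{k+1}$ varies by less than~$1$ on the disk. So Lemma~\ref{l:freeze} applies to~$\cM_{k+1}$ on the whole disk, with a fixed sign~$\sigma$. From then on we apply the frozen case of Proposition~\ref{p:step}. For each $j>k$ we obtain a frozen $j$-model $\widehat\cM_j$ and a function~$\widehat c_j$, both holomorphic on the disk.

At the real points of the disk, each $\widehat\cM_n$ has $\sigma$-seams. For $n\ge k+2$ its nonzero tile weights are equal to~$1$. Together with~\eqref{e:count}, this gives
\[
e^{-O(m)}\le Z_m(\widehat\cM_n)\le(1+L_n^2|W_n|)^{9\lceil m/L_n\rceil^2}.
\]
Combine Lemma~\ref{l:start} with~\eqref{e:step} at the levels below~$n$. Let $m$ tend to infinity along our sequence, and then let $n$ tend to infinity. We get
\[
P=f_*+\sum_{j=k_0}^kf_j+\sum_{j>k}\big(\widehat c_jL_{j+1}^{-2}-\widehat\tau_j\big).
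\]
The last series converges uniformly on the disk, and its modulus is at most $2\sum_{j>k}\sqrt{\heps_j}\le\sqrt{\heps_k}$.
\end{proof}

\subsection{Proof of the Main Technical Theorem}
By Lemma~\ref{l:expansion}, $P$ is real analytic on $J\setminus\{x_c\}$. It remains to construct $\eta$ and~$F$.

Call a sequence of smooth functions~$g_k$, each defined on a subset of~$J$, \emph{negligible} if for every $n\ge0$ we have $\sup|g_k^{(n)}|=O(\exp(-1.05^k))$. The sum of a negligible sequence of functions defined on all of~$J$ is of class~$C^\infty$. Each of the sequences called negligible below has its $n$-th derivatives bounded by a constant times $\sqrt{\heps_k}$ times a power of~$M_{k+1}$, with the constant and the power depending only on~$n$. Such bounds are preserved under multiplication by powers of~$M_{k+1}$. By Cauchy's estimates they hold for $q_k$ and for $c_k-\psi_k(h_k)$ on~$J_k$, and for the function in Lemma~\ref{l:expansion} on $J_k^*\setminus J_{k+1}^*$.

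Fix a $C^\infty$ function $\chi\colon\R\to[0,1]$ that equals~$1$ on $[-2,2]$ and is supported in $(-3,3)$. Put $\chi_k(x):=\chi(M_k(x-x_c)/H_k)$. On~$J$ this function vanishes outside~$J_k^*$ and equals~$1$ on~$J_{k+1}^*$. Define
\[
\eta(x):=x+\sum_{k\ge k_0}\chi_k(x)q_k(x).
\]
This function is of class~$C^\infty$. The derivative of the $k$-th term is at most a constant multiple of $\sqrt{\eps_k}$, with a constant depending only on~$\chi$. So $\eta'\ge1/4$ if $k_0$ is large. On~$J_k^*$ we have
\begin{equation}\label{e:eta}
M_k\eta-h_k=M_k\sum_{j\ge k}\chi_jq_j,
\end{equation}
which is negligible. In particular $\eta(x_c)=\lim_kh_k(x_c)/M_k=0$.

Put $s_k:=L_{k+1}^{-2}\psi_k(M_k\eta)$. For $n\ge1$ the $n$-th derivative of~$\psi_k$ is $O(\mu_k^n)$ on~$\R$. Together with~\eqref{e:eta}, this shows that $f_k-s_k$ is negligible on~$J_k^*$. On the other hand, where $\chi_k\ne1$ we have $|M_k\eta|\ge H_k/2$. The identity
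\[
\psi_k(t)=\log(1+e^{-2\mu_k|t|})-\mu_k\log(1+e^{-2|t|})
\]
then shows that $(1-\chi_k)s_k$ is negligible on~$J$. Therefore
\[
\sum_k\chi_kf_k-\sum_ks_k=\sum_k\chi_k(f_k-s_k)-\sum_k(1-\chi_k)s_k
\]
is of class~$C^\infty$. Since $\sum_kM_k/L_k^2$ converges, we can collect the terms in $\log\cosh(M_k\eta)$ to get
\[
\sum_ks_k=S\circ\eta-\log\cosh\eta+\text{constant}.
\]

Finally, consider $g:=P-f_*-\sum_k\chi_kf_k$. It is continuous on~$J$ and of class~$C^\infty$ away from~$x_c$. On $J_k^*\setminus J_{k+1}^*$ we have
\[
g=\Big(P-f_*-\sum_{j=k_0}^kf_j\Big)+(1-\chi_k)(f_k-s_k)+(1-\chi_k)s_k,
\]
and the three terms are negligible. So every derivative of~$g$ tends to~$0$ at~$x_c$, and $g$ is of class~$C^\infty$ on~$J$. We conclude that $F:=P-S\circ\eta$ is of class~$C^\infty$. Returning to the variable~$\beta$, this proves the theorem. \qed

\end{document}
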